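# The James space and the disc algebra are $K$-spaces

Claude

*Autonomous unpublished manuscript*

In [16], Peck recorded the question whether the James space is a $K$-space. The terms are as follows. A map $F$ from a real quasi-normed space $X$ to a normed space $Y$ is *quasi-linear, with constant $C$,* if it is homogeneous and
$$\|F(x+x')-F(x)-F(x')\|\le C(\|x\|+\|x'\|).$$
It defines a *twisted sum*, the space $Y\times X$ with quasi-norm $|||(y,x)|||=\|y-F(x)\|+\|x\|$. One calls $X$ a *$K$-space* if for each quasi-linear $F:X\to\mathbb R$ there is a linear $\ell$ with $F-\ell$ bounded on the unit ball. Equivalently, the line is complemented in each of its twisted sums with $X$. A space has this property exactly when its completion does [11]. We regard complex spaces as real ones; the complex form of the property follows on taking real parts.

Peck met the question while studying Klee's problem, whether every vector topology is the supremum of a nearly convex topology and a trivial dual topology. He obtained such a decomposition for the twisted sums of the line with the James space, without deciding whether any of them is nontrivial. Klee's problem was later answered negatively by Kalton and Peck [12].

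Kalton [8], Ribe [19] and Roberts [20] showed that $\ell_1$ is not a $K$-space. In the other direction, Kalton [8] established the property for $B$-convex spaces and for $\ell_p$ and $L_p$, $0<p<1$. Kalton and Roberts [13] established it for quotients of $\mathcal L_\infty$-spaces. See [3] for a recent account. Kalton conjectured that a Banach space is a $K$-space whenever its dual has finite cotype (see [9]). The James space $J$ and the disc algebra $A$ are natural test cases. Their duals have cotype 2, by theorems of Pisier [18] and Bourgain [2], but neither space is $B$-convex or a quotient of an $\mathcal L_\infty$-space (see [6], [17]). To our knowledge the question has remained open for both, and for the Hardy spaces $H_p$ of the disc with $p<1$ or $p=\infty$. We settle all these cases.

Let $T$ be a rooted tree. A *segment* is a finite set $\{r:s\le r\le t\}$. For $1<p<\infty$, let $J_p(T)$ be the completion of the finitely supported functions on $T$ under
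$$\|x\|=\sup\Big(\sum_i\Big|\sum_{t\in B_i}x(t)\Big|^p\Big)^{1/p},$$
the supremum being over finite families of disjoint segments $B_i$. Then $J_2(\mathbb N)$ is isomorphic to $J$, and for the dyadic tree $J_2(T)$ is the James tree space.

**Main Theorem.** *The following are $K$-spaces:*

*(a) $J_p(T)$, for every rooted tree $T$ and $1<p<\infty$; in particular, the James space and the James tree space;*

*(b) the disc algebra, $H_\infty$, and every closed subspace of $L_\infty$ of the circle which is invariant under multiplication by $H_\infty$;*

*(c) $H_p$, for $0<p<1$.*

Since $H_p$ is $B$-convex for $1<p<\infty$ and $H_1$ contains a complemented $\ell_1$, it follows that $H_p$, $0<p\le\infty$, is a $K$-space if and only if $p\ne1$. The proof will also show that no sequence of expanders embeds coarsely in $J^*$ or in $L_1/H_1$.

The idea of cutting vectors into pieces and regrouping the pieces along an expanding graph comes from Kalton and Roberts [13]. They cut with characteristic functions, which would destroy bounded $p$-variation or analyticity. In (a) we cut each scale separately, and change the cutting rule for a function only where that function is small. In (b) we cut with an analytic partition of unity obtained from Wolff's proof of the corona theorem. Part (c) reduces to the case of Hilbert space. Five lemmas come first.

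**Definition.** Let $V$ be a set of $n$ elements. A *Markov matrix* on $V$ is a symmetric nonnegative matrix $P$ with row sums $1$. Write $\lambda(P)$ for its norm on the vectors of sum zero in $\ell_2(V)$, and put
$$P(v,S)=\sum_{u\in S}P(v,u),\qquad (Px)_v=\sum_uP(v,u)x_u .$$
A family $(x_v)_{v\in V}$ in a normed space $X$ is *balanced* if $\|x_v\|\le1$ for all $v$ and $\sum x_v=0$.

We say $X$ has the *regrouping property*, with constants $0<\lambda<1$ and $C$, if the following holds. For every Markov matrix with $\lambda(P)\le\lambda$ and every balanced family $(x_v)$, there are $y_{vu}\in X$ such that
$$\|y_{vu}\|\le C,\qquad \sum_uP(v,u)y_{vu}=(Px)_v,\qquad \Big\|\sum_vP(v,u)y_{vu}\Big\|\le\frac12. \tag{1}$$
We always write $z_u=\sum_vP(v,u)y_{vu}$. Observe that $(2z_u)$ is again balanced.

**Lemma 1.** *Suppose $X$ has the regrouping property. There is $\kappa$, depending only on $\lambda$ and $C$, such that each quasi-linear $F:X\to Y$ with constant $1$ satisfies*
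$$\Big\|\sum_iF(x_i)\Big\|\le\kappa\sum_i\|x_i\|\quad\text{whenever}\quad\sum_ix_i=0. \tag{2}$$
*If $Y=\mathbb R$, there is a linear $\ell$ with $|F(x)-\ell(x)|\le\kappa\|x\|$ for all $x$.*

*Proof.* For each $m\ge2$ there is an 8-regular graph on $m^2$ vertices with second eigenvalue at most $5\sqrt2$ (Margulis and Gabber–Galil; see [7, §8]). Take a fixed power of its lazy random walk. This gives, for each $n=m^2$, a Markov matrix $P$ with $\lambda(P)\le\lambda$ and at most $D$ nonzero entries in each row, where $D$ depends only on $\lambda$.

By induction on $k$,
$$\Big\|F\Big(\sum_{i=1}^kw_i\Big)-\sum_{i=1}^kF(w_i)\Big\|\le k\sum_{i=1}^k\|w_i\|.$$
So the supremum $M$ of $\|\sum_vF(x_v)\|$ over balanced families indexed by $V$ is finite. For such a family, the same inequality and (1) give
$$\begin{aligned}
\Big\|\sum_vF(x_v)-\sum_vF((Px)_v)\Big\|&\le Dn,\\
\Big\|\sum_vF((Px)_v)-\sum_{v,u}P(v,u)F(y_{vu})\Big\|&\le CDn,\\
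\Big\|\sum_{v,u}P(v,u)F(y_{vu})-\sum_uF(z_u)\Big\|&\le CDn.
\end{aligned}$$
Hence $M\le M/2+(2C+1)Dn$, that is, $M\le(4C+2)Dn$.

Now let $x_1,\dots,x_N$ be nonzero with sum zero, scaled so that $\sum\|x_i\|=N$. Cut $x_i$ into $\lceil\|x_i\|\rceil$ equal parts. There are at most $2N$ parts, and after adjoining zeros we have a balanced family of size $m^2\le8N$. The sum of the values of $F$ has not changed. This proves (2), with $\kappa=8(4C+2)D$.

If $Y=\mathbb R$, put
$$\rho(x)=\inf\Big\{\sum_i\big(F(x_i)+\kappa\|x_i\|\big):\sum_ix_i=x\Big\}.$$
By (2), $\rho(x)\ge F(x)-\kappa\|x\|$, so $\rho$ is finite, and it is sublinear. Choose a linear $\ell\le\rho$. Then $\ell(x)\le F(x)+\kappa\|x\|$, and replacing $x$ by $-x$ gives the other inequality. ∎

**Notation.** In the next two lemmas, $0<\tau\le1/4$ and $P$ is a Markov matrix with $\lambda(P)\le\tau^2$. For $S\subset V$ put
$$\Gamma(S)=\{u:P(u,S)>\tau\}.$$
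The map $\Gamma$ preserves inclusion. If $|S|\le\tau n/2$, then $P(1_S-|S|/n)$ exceeds $\tau/2$ on $\Gamma(S)$, while its squared $\ell_2$-norm is at most $\tau^4|S|$. Thus
$$|\Gamma(S)|\le4\tau^2|S|\le|S|/4\quad\text{if }|S|\le\tau n/2. \tag{3}$$
Similarly, a balanced family $(\xi_v)$ in an inner product space has $\sum\|(P\xi)_v\|^2\le\tau^4n$, so
$$|\{v:\|(P\xi)_v\|>\tau\}|\le\tau^2n\le\tau n/4. \tag{4}$$

**Lemma 2.** *If $|S|\le\tau n/2$, there are sets $R_S(v)\subset V$, $v\in S$, such that*
$$P(v,R_S(v))\le\tau\quad(v\in S),\qquad\sum_{v\in S:\ u\notin R_S(v)}P(v,u)\le\tau\quad(u\in V).$$

*Proof.* Put $S_1=S$. As long as $S_i$ is nonempty, (3) lets us choose $v_i\in S_i\setminus\Gamma(\Gamma(S_i))$. Set $R_S(v_i)=\Gamma(S_i)$ and $S_{i+1}=S_i\setminus\{v_i\}$. The first inequality holds by the choice of $v_i$. Given $u$, let $i$ be the least index with $u\notin\Gamma(S_i)$; if there is none, the sum is empty. Every $v$ occurring in the sum lies in $S_i$, so the sum is at most $P(u,S_i)\le\tau$. ∎

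**Remark.** Lemma 2 gives the regrouping property for inner product spaces, with absolute constants. Take $\tau=1/6$, $f_v=(Px)_v$ and $S=\{v:\|f_v\|>\tau\}$. For $v\notin S$ put $y_{vu}=f_v$. For $v\in S$ put $y_{vu}=0$ if $u\in R_S(v)$, and $y_{vu}=f_v/(1-P(v,R_S(v)))$ otherwise. Then $\|y_{vu}\|\le2$ and $\|z_u\|\le3\tau$. Doing this in each coordinate recovers the Kalton–Roberts theorem for $\ell_\infty$.

For the James space the set $S$ varies along the tree, and the choice made for $v$ must persist as long as $v$ stays in $S$. The next lemma is a weighted form of the nonblocking property of expanders found by Feldman, Friedman and Pippenger [4]. The closing-off device in its proof is akin to one in [1].

**Lemma 3.** *For each node $t$ of a finite rooted tree, let $S(t)\subset V$ have at most $\tau n/4$ elements. There are numbers $\theta_{vu}(t)\in[0,2]$, for $v\in S(t)$ and $u\in V$, such that*

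*(i) $\sum_uP(v,u)\theta_{vu}(t)=1$;*

*(ii) $\sum_{v\in S(t)}P(v,u)\theta_{vu}(t)\le4\tau$;*

*(iii) $\theta_{vu}(t)=\theta_{vu}(s)$ if $s$ is the parent of $t$ and $v\in S(s)\cap S(t)$.*

*Proof.* Call $S$ *closed* if $\Gamma(\Gamma(S))\subset S$. An intersection of closed sets is closed. If $|S|\le\tau n/4$, the sets $S_0=S$, $S_{i+1}=S\cup\Gamma(\Gamma(S_i))$ increase. By (3) and induction they have at most $2|S|$ elements, and their union is closed. So we may enlarge the sets $S(t)$ and assume that they are closed, with $|S(t)|\le\tau n/2$.

Starting at the root, we construct sets $R(t,v)$, $v\in S(t)$, with
$$P(v,R(t,v))\le2\tau,\qquad\sum_{v\in S(t):\ u\notin R(t,v)}P(v,u)\le2\tau. \tag{5}$$
At the root use Lemma 2. If $t$ has parent $s$, let $U=S(s)\cap S(t)$ and put
$$R(t,v)=\begin{cases}R(s,v),&v\in U,\\ R_{S(t)}(v)\cup\Gamma(U),&v\in S(t)\setminus U.\end{cases}$$
Since $U$ is closed, $P(v,\Gamma(U))\le\tau$ for $v\notin U$. This gives the first inequality in (5).

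If $u\in\Gamma(U)$, only elements of $U$ occur in the sum in (5), so it is at most the corresponding sum at $s$. If $u\notin\Gamma(U)$, the elements of $U$ contribute at most $P(u,U)\le\tau$, and the others contribute at most $\tau$ by Lemma 2. Thus (5) holds at $t$.

Finally let $\theta_{vu}(t)$ be $0$ for $u\in R(t,v)$, and $(1-P(v,R(t,v)))^{-1}$ otherwise. ∎

**Notation.** Let $T$ be finite and $\alpha=1/p$. Form $T^+$ by adjoining a node $o$ as parent of the root. For $h:T^+\to\mathbb R$ and $t\in T$ with parent $s$, put $\Delta h(t)=h(t)-h(s)$. A *weight* is a nonnegative function on $T$ with sum at most $1$.

The next lemma rests on the familiar description of bounded $p$-variation as Hölder continuity after a change of variable; compare [18].

**Lemma 4.** *(i) If $x\in J_p(T)$ and $\|x\|\le1$, there are a weight $m$ and finitely many functions $h^0,h^1,\dots$ on $T^+$ such that*
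$$|h^k|\le1,\qquad|\Delta h^k|\le2^km,\qquad x=4\sum_k2^{-k\alpha}\Delta h^k.$$

*(ii) If $m$ is a weight and finitely many functions $h^k$ satisfy $|h^k|\le\eta$ and $|\Delta h^k|\le2^km$, then*
$$\Big\|\sum_k2^{-k\alpha}\Delta h^k\Big\|\le c\,\eta^{1-\alpha},$$
*where $c$ depends only on $p$.*

*Proof.* (i) Let $W(t)$ be the $p$th power of the norm of the restriction of $x$ to $\{r:r\ge t\}$. Put $m(t)=W(t)-\sum_rW(r)$, the sum being over the children of $t$. Then $m\ge0$ and $\sum_t m(t)=\|x\|^p$.

Let $B$ be a segment with least element $s$, and write $m(B)=\sum_{t\in B}m(t)$. Let $r$ run over the nodes outside $B$ whose parents are in $B$. The subtrees at these nodes are disjoint from $B$ and from one another. Therefore
$$m(B)=W(s)-\sum_rW(r)\ge\Big|\sum_{t\in B}x(t)\Big|^p.$$

Define $f$ by $f(o)=0$ and $\Delta f=x$; then $|f|\le1$. Give the edge from $t$ to its parent the length $m(t)$, and let $d$ be the resulting pseudometric on $T^+$. A path has at most two monotone parts, so $|f(s)-f(t)|\le2d(s,t)^\alpha$. For $k\ge0$ put
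$$f_k(t)=\min_s\big(f(s)+2^{1+k(1-\alpha)}d(s,t)\big).$$
Then $|\Delta f_k|\le2^{1+k(1-\alpha)}m$. Since $d^\alpha\le2^{k(1-\alpha)}d$ when $d\ge2^{-k}$, we have $0\le f-f_k\le2^{1-k\alpha}$, and $f_k=f$ for large $k$. With $f_{-1}=0$, the functions $h^k=2^{k\alpha}(f_k-f_{k-1})/4$ are as required.

(ii) The sum of $\Delta h^k$ over a segment $B$ has modulus at most $\min(2\eta,2^km(B))$. If $m(B)>0$, splitting the following series at $2^k=\eta/m(B)$ gives
$$\sum_k2^{-k\alpha}\min(2\eta,2^km(B))\le c\,\eta^{1-\alpha}m(B)^\alpha.$$
This also holds if $m(B)=0$. Take $p$th powers and add over disjoint segments. ∎

The last lemma is a corona theorem in which each solution is bounded separately, independently of the number of functions. The argument is Wolff's; we go through it to check this uniformity.

**Lemma 5.** *There is an absolute constant $C_0\ge1$ with the following property. Let $a_1,\dots,a_N\ge0$ have sum $1$, and let $\varphi_j\in H_\infty$ satisfy $\|\varphi_j\|\le1$ and $\sum a_j|\varphi_j|^2\ge1/2$ throughout the disc. Then there are $\psi_j\in H_\infty$ with $\|\psi_j\|\le C_0$ and $\sum a_j\varphi_j\psi_j=1$.*

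*Proof.* Let $d\mu=\log(1/|z|)\,dx\,dy$. We use two facts from [5, VI.3 and VIII.1].

First, if $\|\varphi\|_{H_\infty}\le1$, then $|\varphi'|^2d\mu$ is a Carleson measure with an absolute constant.

Second (Wolff), suppose $G$ is smooth near the closed disc, and $|G|^2d\mu$ and $|\partial G|\,d\mu$ have Carleson constants $B_1$ and $B_2$. Then $\bar\partial b=G$ has a solution, continuous on the closed disc, whose modulus on the circle is at most an absolute multiple of $\sqrt{B_1}+B_2$.

By dilation and normal families, we may assume that the $\varphi_j$ are analytic near the closed disc. Put
$$s=\sum_i a_i|\varphi_i|^2,\qquad g_j=\bar\varphi_j/s,\qquad G_{jk}=g_j\,\bar\partial g_k .$$
Fix $j,k$ and let $\omega^2=|\varphi_j'|^2+|\varphi_k'|^2+\sum_i a_i|\varphi_i'|^2$. We have $1/2\le s\le1$, $|\partial s|=|\bar\partial s|\le\omega$, and $|\partial\bar\partial s|\le\omega^2$. Also
$$\partial g_j=-\frac{\bar\varphi_j\,\partial s}{s^2},\qquad
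\bar\partial g_k=\frac{\overline{\varphi_k'}}{s}-\frac{\bar\varphi_k\,\bar\partial s}{s^2},$$
$$\partial\bar\partial g_k=-\frac{\overline{\varphi_k'}\,\partial s+\bar\varphi_k\,\partial\bar\partial s}{s^2}+\frac{2\bar\varphi_k|\partial s|^2}{s^3}.$$
So $|G_{jk}|^2$ and $|\partial G_{jk}|$ are at most absolute multiples of $\omega^2$. Because $\sum a_i=1$, the first fact gives $\omega^2d\mu$ an absolute Carleson constant. The second then gives solutions of $\bar\partial b_{jk}=G_{jk}$ bounded on the circle by an absolute constant $C_1$. Set
$$\psi_j=g_j+\sum_ka_k(b_{jk}-b_{kj})\varphi_k.$$
From $\sum a_k\varphi_kg_k=1$ we obtain $\bar\partial\psi_j=0$ and $\sum a_j\varphi_j\psi_j=1$. Finally, $\|\psi_j\|\le2+2C_1$. ∎

*Proof of Main Theorem.* For (a), by Lemma 1 it is enough to prove the regrouping property for the finitely supported vectors. Any finite set of them lies in the space of a finite subtree containing the root. So we may suppose $T$ finite, provided the constants depend only on $p$.

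Choose $\tau\le1/4$ with $16c(3\tau)^{1-\alpha}\le1/2$. Let $\lambda(P)\le\tau^2$ and let $(x_v)$ be balanced. Lemma 4(i) gives weights $m_v$ and functions $h_v^k$. Denote averages over $V$ by a bar, and put
$$g_v^k=\tfrac12\big((Ph^k)_v-\bar h^k\big),\qquad\nu_v=\tfrac12\big((Pm)_v+\bar m\big).$$
Each $\nu_v$ is a weight. Since $\bar x=0$,
$$(Px)_v=8\sum_k2^{-k\alpha}\Delta g_v^k,\qquad|g_v^k|\le1,\qquad|\Delta g_v^k|\le2^k\nu_v. \tag{6}$$

Fix $k$, and omit it from the functions for the moment. For $t\in T^+$ let $S(t)=\{v:|g_v(t)|>\tau\}$. The scalars $\frac12(h_v(t)-\bar h(t))$ are balanced, so $|S(t)|\le\tau n/4$ by (4). Take $\theta_{vu}(t)$ from Lemma 3, and let it be $0$ for $v\notin S(t)$. Put
$$g_v'=\max(-\tau,\min(\tau,g_v)),\qquad g_v''=g_v-g_v',\qquad g_{vu}=g_v'+\theta_{vu}g_v''.$$
Then $g_v''(t)=0$ unless $v\in S(t)$. By (i) and (ii) of Lemma 3,
$$\sum_uP(v,u)g_{vu}=g_v,\qquad|g_{vu}|\le2,\qquad\Big|\sum_vP(v,u)g_{vu}\Big|\le5\tau. \tag{7}$$
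We also have
$$|\Delta g_{vu}|\le2|\Delta g_v|\le2^{k+1}\nu_v. \tag{8}$$
Indeed, let $s$ be the parent of $t$. If $v\in S(s)\cap S(t)$, then $\theta_{vu}$ has the same value at $s$ and $t$. Otherwise $g_v''$ vanishes at one of these nodes. In both cases $|\Delta(\theta_{vu}g_v'')(t)|\le2|\Delta g_v''(t)|$. Moreover $|\Delta g_v'|+|\Delta g_v''|=|\Delta g_v|$, because $g_v'$ and $g_v''$ are nondecreasing functions of $g_v$. This proves (8).

Restore the index $k$ and define
$$y_{vu}=8\sum_k2^{-k\alpha}\Delta g_{vu}^k.$$
The identity in (1) follows from (6) and (7). Lemma 4(ii), applied to the functions $\frac12g_{vu}^k$ and the weight $\nu_v$, gives $\|y_{vu}\|\le16c$. Applied to $\frac12\sum_vP(v,u)g_{vu}^k$ and the weight $(P\nu)_u$, it gives
$$\|z_u\|\le16c(3\tau)^{1-\alpha}\le\tfrac12 .$$
This proves (a).

For (b), first let $X\subset L_\infty$ be invariant under multiplication by $H_\infty$. Take $\tau=1/(8C_0)$, let $\lambda(P)\le\tau^2$, and let $(x_v)$ be balanced in $X$. Put $f_v=(Px)_v$ and, for $\zeta$ on the circle,
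$$S(\zeta)=\{v:|f_v(\zeta)|>\tau\}.$$
By (4), $|S(\zeta)|\le\tau n/4$ almost everywhere. Fix the sets of Lemma 2 once for each of the finitely many possible $S$. Then the sets
$$E_{vu}=\{\zeta:v\in S(\zeta),\ u\in R_{S(\zeta)}(v)\}$$
are measurable, and $\sum_uP(v,u)1_{E_{vu}}\le\tau$ almost everywhere.

Let $\varphi_{vu}$ be an outer function of modulus $\tau$ on $E_{vu}$ and $1$ on the rest of the circle. Taking Poisson integrals, we get $\sum_uP(v,u)\log|\varphi_{vu}|\ge\tau\log\tau$ throughout the disc. By convexity,
$$\sum_uP(v,u)|\varphi_{vu}|^2\ge\tau^{2\tau}\ge\tfrac12.$$
For each $v$, Lemma 5 gives $\psi_{vu}\in H_\infty$ with $\|\psi_{vu}\|\le C_0$ and $\sum_uP(v,u)\varphi_{vu}\psi_{vu}=1$. Put
$$y_{vu}=\varphi_{vu}\psi_{vu}f_v\in X.$$
Then $\|y_{vu}\|\le C_0$, and the identity in (1) holds.

For almost every $\zeta$ we have $|y_{vu}(\zeta)|\le C_0\tau$, except when $v\in S(\zeta)$ and $u\notin R_{S(\zeta)}(v)$. For fixed $u$, the sum of $P(v,u)$ over these exceptional $v$ is at most $\tau$, by Lemma 2. Therefore $\|z_u\|\le2C_0\tau=1/4$, and $X$ has the regrouping property.

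If the $x_v$ belong to the disc algebra, carry out this construction in $H_\infty$. Choose a Fejér mean operator $\sigma$ with $\|f_v-\sigma f_v\|\le1/4$ for all $v$. The functions $\sigma y_{vu}+f_v-\sigma f_v$ lie in $A$ and satisfy (1) with $C=C_0+1$. Lemma 1 now gives (b).

For (c), let $h_I$ be the Haar function of a dyadic interval $I\subset[0,1)$, normalized by $|h_I|=1_I$. Let $E$ be the space of finite sums $f=\sum a_Ih_I$ with complex coefficients, with the $p$-norm
$$\|f\|=\|\mathcal Sf\|_{L_p},\qquad\mathcal Sf=\Big(\sum_I|a_I|^21_I\Big)^{1/2}.$$
Its completion is dyadic $H_p$, which is isomorphic to $H_p$ by a theorem of Wojtaszczyk [21]. So let $F:E\to\mathbb R$ be quasi-linear with constant $1$. Below, $C$ denotes constants depending only on $p$.

Let $E_I$ be the span of the $h_L$ with $L\subset I$, and let $Q_I$ be the coordinate projection onto it. On $E_I$ put $|f|_I=|I|^{1/p-1/2}\|f\|_{L_2}$. Hölder's inequality gives $\|f\|\le|f|_I$. By the Remark and Lemma 1, there are linear functionals $\ell_I$ on $E_I$ and an absolute constant $\kappa$ with
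$$|F(f)-\ell_I(f)|\le\kappa|f|_I\qquad(f\in E_I).$$
If $L'$ is the parent of $L$, it follows that $|(\ell_L-\ell_{L'})(f)|\le C|f|_L$ on $E_L$. Define a linear functional on $E$ by the finite sum
$$\ell(f)=\ell_{[0,1)}(f)+\sum_{L\ne[0,1)}(\ell_L-\ell_{L'})(Q_Lf).$$
For $f\in E_I$, the terms with $L\supset I$ telescope, and those with $L\cap I=\emptyset$ vanish. Apply the Cauchy–Schwarz inequality to each generation of subintervals of $I$. Since $p<1$,
$$|\ell(f)-\ell_I(f)|\le C\sum_{k\ge1}(2^{-k}|I|)^{1/p-1/2}\,2^{k/2}\|f\|_{L_2}\le C|f|_I.$$
So $G=F-\ell$ satisfies
$$|G(f)|\le C|f|_I\qquad\text{for all $I$ and all } f\in E_I. \tag{9}$$

Next we use the standard atomic decomposition. Given $f=\sum a_Lh_L$, put $s(I)=(\sum_{L\supset I}|a_L|^2)^{1/2}$. For $k\in\mathbb Z$ and each maximal $I$ with $s(I)>2^k$, let $f_{k,I}$ be the sum of the terms $a_Lh_L$ with $L\subset I$ and $s(L)\le2^{k+1}$. Each nonzero term of $f$ occurs exactly once. Also $\mathcal Sf_{k,I}\le2^{k+1}1_I$, and for fixed $k$ the intervals $I$ are disjoint subsets of $\{\mathcal Sf>2^k\}$. Thus $f$ is a finite sum of vectors $f_i\in E_{I_i}$ with
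$$\sum_i|f_i|_{I_i}^p\le\sum_k2^{(k+1)p}\,|\{\mathcal Sf>2^k\}|\le C\|f\|^p. \tag{10}$$

Finally we need Kalton's inequality [8],
$$\Big|G\Big(\sum f_i\Big)-\sum G(f_i)\Big|\le C\Big(\sum\|f_i\|^p\Big)^{1/p}. \tag{11}$$
To verify it, suppose there are $N$ terms and $\sum\|f_i\|^p\le1$. Replacing the two smallest by their sum preserves this bound and changes $\sum G(f_i)$ by at most $(2/N)^{1/p}$. Repeat, and note that $\sum_N(2/N)^{1/p}<\infty$.

Together, (9), (10) and (11) give $|G(f)|\le C\|f\|$ on $E$, which proves (c). ∎

**Corollary.** *Let $Z$ be a quasi-Banach space with a closed locally convex subspace $Y$. If $Z/Y$ is isomorphic to one of the spaces in (a) or (b), then $Z$ is isomorphic to a Banach space.*

*Proof.* By [11], $Z$ is isomorphic to the twisted sum defined by a quasi-linear $F:X\to Y$, where $X$ is the space in question. We have shown that a dense subspace $X_0$ of $X$ has the regrouping property. By (2),
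$$\Big\|\sum F(x_i)-F\Big(\sum x_i\Big)\Big\|\le C\sum\|x_i\|\qquad(x_i\in X_0).$$
Hence $|||\sum w_i|||\le(C+1)\sum|||w_i|||$ on the dense subspace $Y\times X_0$. That subspace is therefore normable, and so is $Z$. ∎

The regrouping property also has a consequence in metric geometry. Ozawa [15] showed that expanders do not embed coarsely in a Banach space whose ball embeds uniformly in Hilbert space. Lafforgue [14] constructed particular expanders which embed coarsely in no $B$-convex space. Neither $J^*$ nor $L_1/H_1$ is $B$-convex, and the ball of $J^*$ does not embed uniformly in any reflexive space [10]. Nevertheless we have the following.

**Theorem.** *Let $X$ be one of the spaces in (a) or (b). There is a constant $C_X$ such that, for every Markov matrix $P$ with second largest eigenvalue $\lambda_2<1$ and all $\phi_v\in X^*$,*
$$\frac1{n^2}\sum_{v,u}\|\phi_v-\phi_u\|\le\frac{C_X}{1-\lambda_2}\cdot\frac1n\sum_{v,u}P(v,u)\|\phi_v-\phi_u\|.$$
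*In particular, no sequence of expanders embeds coarsely, with common moduli, in $J^*$, $A^*$, $H_\infty^*$ or $L_1/H_1$.*

*Proof.* Let $X_0$ be a dense subspace with the regrouping property, with constants $\lambda$ and $C$. Put
$$\mathcal E(P)=\sum_{v,u}P(v,u)\|\phi_v-\phi_u\|,\qquad M=\sup\sum_v\phi_v(x_v),$$
the supremum being over balanced families in $X_0$.

Suppose first that $\lambda(P)\le\lambda$. By (1),
$$\sum_v\phi_v(x_v)-\sum_u\phi_u(z_u)=\sum_{v,u}P(v,u)(\phi_v-\phi_u)(x_v+y_{vu}).$$
So $M\le M/2+(C+1)\mathcal E(P)$. For any vectors $w_v$ in the unit ball of $X_0$, the family $\frac12(w_v-\bar w)$ is balanced. It follows that $\sum_v\|\phi_v-\bar\phi\|\le2M$, and therefore
$$\frac1n\sum_{v,u}\|\phi_v-\phi_u\|\le4M\le8(C+1)\mathcal E(P).$$

In general apply this to $Q=((I+P)/2)^r$, where $r=\lceil2\log(1/\lambda)/(1-\lambda_2)\rceil$. Then $\lambda(Q)\le\lambda$, and $\mathcal E(Q)\le r\,\mathcal E(P)$ by the triangle inequality. This proves the stated inequality.

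A coarse embedding of expanders would keep its right side bounded. The left side would tend to infinity, since most pairs of vertices in a large graph of bounded degree are far apart. The assertion for $L_1/H_1$ follows because this space embeds isometrically in $H_\infty^*$. ∎

Every $n$-point metric space embeds isometrically in $\ell_\infty^n$. So the theorem includes another proof that $L_1/H_1$ has finite cotype, although it does not give Bourgain's exponent 2. The proof of (b) uses outer functions and the corona construction in one variable, and it does not decide whether the ball and polydisc algebras in several variables are $K$-spaces.
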